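\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem,booktabs}
\usepackage[round,authoryear]{natbib}
\usepackage[colorlinks=true,citecolor=red,linkcolor=red]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{assumption}{Assumption}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{example}{Example}

\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathcal X}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\dd}{\mathsf d}
\DeclareMathOperator{\bal}{bal}

\title{Gaussian Approximation under Unrestricted Covariance:\\ Discrepancy in Place of Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

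\begin{document}
\maketitle

\begin{abstract}
For maxima of sums of independent vectors in $\R^d$ with unrestricted covariance, \citet{GZ} bounded the error of the Gaussian critical value by $n^{-1/3}$ up to logarithms. Later work reached $n^{-1/2}g\log d$ for bounded data, where $g$ is the Gaussian width. We show that, at any fixed level and up to a power of $\log n$, the factor $\log d$ can be replaced by $\Gamma+g^2$, where $\Gamma$ measures how well the possible observations can be balanced by signs. The new factor is always $O(\log d)$, can stay bounded as $d\to\infty$, and has the optimal dependence on $\Gamma$.

We also show that if any $m$ possible observations can be balanced to within $Am^\theta$, $\theta<1/2$, then the sum can be coupled with its Gaussian counterpart to within $An^{\theta-1/2}$ in maximum norm, up to a power of $\log n$ and uniformly in $d$. One consequence is a near-$n^{-1/2}$ strong approximation of the empirical distribution function on $\R^k$ for every fixed $k$. Both proofs rest on a uniform bound for randomly signed traces of Hessians.
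\end{abstract}

\section{Introduction and Main Results}\label{sec:intro}

Consider independent centered random vectors $X_1,\ldots,X_n$ in $\R^d$. Put $W=n^{-1/2}\sum_iX_i$ and $\Sigma=\operatorname{Cov}(W)$, and let $Z\sim N(0,\Sigma)$. For $a\in\R^d$, write
\[
T_n(a)=\max_{j\le d}(W_j+a_j),\qquad T_n^G(a)=\max_{j\le d}(Z_j+a_j),
\]
and let $c^G_{n,1-\alpha}(a)$ be the lower $(1-\alpha)$-quantile of $T_n^G(a)$. We use the two assumptions of \citet{GZ}.

\begin{assumption}[Subexponential tail]\label{as:tail}
$\E\exp(|X_{ij}|/B_n)\le2$ for all $i$ and $j$.
\end{assumption}

\begin{assumption}[Marginal variance]\label{as:var}
$\Sigma_{jj}\ge b^2>0$ for all $j$.
\end{assumption}

Let $g=\E\max_j|Z_j|/\Sigma_{jj}^{1/2}$ and $L=\log(ed)$, so that $2/\pi\le g^2\le2L$. For a bounded set $\X\subset\R^d$, define the \emph{balancing numbers}
\[
\bal_m(\X)=\sup_{x_1,\ldots,x_m\in\X}\ \min_{\|\lambda\|_1=m}\Big\|\sum_{k=1}^m\lambda_kx_k\Big\|_\infty,
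\qquad
\Gamma(\X)=\sup_{m\ge1}\ \bal_m(\X)\min\big\{1,\sqrt{L/m}\big\}.
\]
Taking $\lambda\in\{-1,1\}^m$ shows that $\bal_m(\X)$ is at most the largest combinatorial discrepancy of $m$ points of $\X$. With $R=\sup_{x\in\X}\|x\|_\infty$, random signs give $\bal_m(\X)\le R\sqrt{2mL}$. Hence
\begin{equation}\label{eq:worst}
R\le\Gamma(\X)\le\sqrt2\,RL .
\end{equation}

\begin{theorem}\label{thm:level}
There is a universal constant $C$ such that the following holds under Assumptions~\ref{as:tail} and~\ref{as:var}. Let $\X$ be any bounded Borel set with $\max_i\Pp(X_i\notin\X)\le(2dn)^{-8}$. Then, for every $a\in\R^d$ and $\alpha\in(0,1)$,
\begin{equation}\label{eq:level}
\left|\Pp\{T_n(a)>c^G_{n,1-\alpha}(a)\}-\alpha\right|
\le\frac{C\{\log(en)\}^C}{(1-\alpha)^2}\cdot\frac{g\{\Gamma(\X)+Rg^2+B_n\}}{b\sqrt n}.
\end{equation}
\end{theorem}

The second theorem treats all shifts $a$ at once, because $\sup_a|T_n(a)-T_n^G(a)|=\|W-Z\|_\infty$.

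\begin{theorem}\label{thm:coupling}
Let $X_1,\ldots,X_n$ be independent, not necessarily centered, with values in $\X$. Put $W=n^{-1/2}\sum_i(X_i-\E X_i)$. Suppose that $\bal_m(\X)\le Am^\theta$ for all $m$, where $0\le\theta<1/2$. Then for every $\epsilon\in(0,1)$ there is a coupling of $W$ and $Z\sim N(0,\operatorname{Cov}W)$ with
\begin{equation}\label{eq:coupling}
\Pp\left[\|W-Z\|_\infty>C_\theta An^{\theta-1/2}\{\log(en/\epsilon)\}^C\right]\le\epsilon .
\end{equation}
Here $C$ is universal, and $C_\theta$ depends only on $\theta$ and is bounded for $\theta\le1/4$. If Assumption~\ref{as:var} also holds, the left side of \eqref{eq:level} is at most $C_\theta b^{-1}gAn^{\theta-1/2}\{\log(en)\}^C$ for all $a$ and $\alpha$.
\end{theorem}

Neither theorem restricts the rank or the correlations of $\Sigma$. In Theorem~\ref{thm:level}, the cube of radius $9B_n\log(2dn)$ is always a valid choice of $\X$. For $\alpha\le1/2$, \eqref{eq:worst} then gives the bound $C_bB_nn^{-1/2}\{\log(2dn)\}^{5/2}\{\log(en)\}^C$, in which the cubic-root term of \citet[Theorem~1]{GZ} does not appear.

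The $n^{-1/2}$ rate itself is known \citep{LM,CCKK26}, and the sharpest result is that of \citet{HC}. For data bounded by $R$ with unit variances, their bound is $CRgL/\sqrt n$. It cannot be improved in terms of $R$, $g$ and $d$ alone \citep{CCKK26}. Theorem~\ref{thm:level} replaces $RL$ by $\Gamma+Rg^2$, which is at most $4RL$. For an array with no structure, their bound remains better by the first factor in \eqref{eq:level}. For other arrays the gain can be a power of $n$.

For example, suppose the coordinates are functions from a convex symmetric class whose metric entropy at scale $\eta$ is $O(\eta^{-p})$, $p<2$. Discretizing the class and applying the bound of He and Cheng gives the rate $n^{-(2-p)/(4+2p)}$, uniformly in $d$. Up to logarithms, we obtain
\[
n^{-1/2}\quad(p\le1),\qquad\qquad n^{-1/2}\min\{L,n\}^{1-1/p}\quad(1<p<2).
\]
At $p=1$ this improves $n^{-1/6}$ to $n^{-1/2}$. Appendix~\ref{app:examples} gives the details and the application to empirical distribution functions. It also shows that the factors $\Gamma$ and $An^\theta$ cannot be improved. Table~\ref{tab} summarizes the comparison, and Appendix~\ref{app:lit} discusses earlier work.

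\begin{table}[tbp]
\centering\small
\caption{Error of the Gaussian critical value under unrestricted covariance, for bounded data and fixed $\alpha$. Powers of $\log n$ are suppressed.}\label{tab}
\begin{tabular}{lccc}
\toprule
Results & Rate in $n$ & Complexity factor & One coupling for all $a$\\
\midrule
\citet{CCKK22} & $n^{-1/4}$ & $L^{5/4}$ & $\times$\\
\citet{GZ} & $n^{-1/3}$ & $L^{7/3}$ & $\times$\\
\citet{LM} (i.i.d.) & $n^{-1/2}$ & $L^{5/2}$ & $\times$\\
\citet{CCKK26} & $n^{-1/2}$ & $gL$ & $\times$\\
\citet{HC} & $n^{-1/2}$ & $gL$ & $\times$\\
Theorem~\ref{thm:level} & $n^{-1/2}$ & $g(\Gamma+g^2)$ & $\times$\\
Theorem~\ref{thm:coupling} & $n^{\theta-1/2}$ & $gA$ & $\checkmark$\\
\bottomrule
\end{tabular}
\end{table}

\paragraph{Contributions.}
We identify discrepancy as a quantity that can replace the dimension in Gaussian approximation. The proof has three main ingredients.
\begin{itemize}
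\item We pass from $W$ to $Z$ by interpolations that involve only second derivatives. Each error is a trace $\sum_i\omega_iH_{ii}$, where $H$ is a Hessian and the $\omega_i$ are centered random weights.
\item We bound this trace uniformly in $H$ by writing $H$ as a mixture of rank-one matrices $zz^\top$, with $z$ in a set whose entropy is controlled by the balancing numbers. For Lipschitz test functions the mixture comes from $K$-convexity.
\item For orthant probabilities the mixture comes from a reversible Markov chain on the $d$ coordinates. This is why Theorem~\ref{thm:level} sees the balancing numbers only up to about $m=\log d$.
\end{itemize}

\paragraph{Organization.}
Section~\ref{sec:pre} reduces Theorem~\ref{thm:level} to bounded standardized data. Section~\ref{sec:smooth} introduces the test functions and states the Hessian bound. Section~\ref{sec:path} carries out the interpolations, and Section~\ref{sec:final} completes both proofs. The Hessian bound is proved in Appendix~\ref{app:hess}.

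\paragraph{Notations.}
The letters $C,c$ denote positive universal constants that may change between occurrences. We write $\xi$ for a standard normal variable, $G$ for a standard Gaussian vector, and $\varepsilon_i$ for independent uniform signs, all independent of everything else. The standard normal density and distribution function are $\varphi$ and $\Phi$. For a positive semidefinite matrix $S$, put $\varrho(S)=\max_jS_{jj}^{1/2}$. A random vector $\omega$ is called \emph{subgaussian} if $\E e^{\langle y,\omega\rangle}\le e^{C_*\|y\|_2^2}$ for all $y$, where $C_*$ is a fixed large universal constant. Adding the origin to $\X$ does not change $\bal_m(\X)$, so we assume $0\in\X$.

\section{Preprocessing}\label{sec:pre}

From now on the $X_i$ need not be centered, and $W=n^{-1/2}\sum_i(X_i-\E X_i)$. Theorem~\ref{thm:level} follows from the next statement, which is proved in Section~\ref{sec:final}.

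\begin{proposition}\label{prop:std}
Let the $X_i$ be independent with values in $\X\subset[-R,R]^d$, and let $\Sigma_{jj}=1$ for all $j$. Suppose that $\max\{1,g^2\}\le D\le4L$ and that $\bal_m(\X)\le RD\max\{1,\sqrt{m/L}\}$ for all $m$. Whenever $\Pp\{T_n^G(a)\le t\}\ge p_0>0$,
\[
\left|\Pp\{T_n(a)\le t\}-\Pp\{T_n^G(a)\le t\}\right|\le\frac{C\{\log(en)\}^C}{p_0^2}\cdot\frac{gRD}{\sqrt n}.
\]
\end{proposition}

We also use that, for unit variances, $T_n^G(a)$ has a density bounded by $1+g$ (Lemma~\ref{lem:gauss}).

\begin{proof}[Proof of Theorem~\ref{thm:level}]
We may assume $gB_n/(b\sqrt n)\le c(1-\alpha)^2$, since otherwise the bound is trivial. Note that $b\le2B_n$. Put $\widetilde X_i=X_i\mathbf 1\{X_i\in\X\}$. By Cauchy--Schwarz,
\[
\E(X_{ij}-\widetilde X_{ij})^2\le CB_n^2(2dn)^{-4}.
\]
Let $\widetilde W$ be the centered normalized sum of the $\widetilde X_i$, and let $(Z,\widetilde Z)$ be a centered Gaussian pair with the covariance of $(W,\widetilde W)$. The display and a union bound show that each of $\|W-\widetilde W\|_\infty$ and $\|Z-\widetilde Z\|_\infty$ is at most $CB_n/n$ with probability at least $1-1/n$. They also show that $\widetilde\sigma_j=(\operatorname{Var}\widetilde W_j)^{1/2}\ge\Sigma_{jj}^{1/2}/2$, and that the Gaussian width $\widetilde g$ of $(\widetilde Z_j/\widetilde\sigma_j)_j$ is at most $Cg$.

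Divide coordinate $j$ by $\widetilde\sigma_j$. By \eqref{eq:worst}, Proposition~\ref{prop:std} applies with radius $2R/b$ and $D=\Gamma(\X)/R+\widetilde g^2$. Put $a_j'=\{a_j-c^G_{n,1-\alpha}(a)\}/\widetilde\sigma_j$. Outside an event of probability $1/n$, the event $\{T_n(a)\le c^G_{n,1-\alpha}(a)\}$ lies between the two events
\[
\Big\{\max_j(\widetilde W_j/\widetilde\sigma_j+a'_j)\le\pm CB_n/(bn)\Big\}.
\]
The same holds for $Z$ and $\widetilde Z$. By the density bound, the two Gaussian events have probabilities within $CgB_n/(bn)$ of $1-\alpha$. Apply Proposition~\ref{prop:std} to both, with $p_0=(1-\alpha)/2$.
\end{proof}

\section{Smooth approximation of event probabilities}\label{sec:smooth}

\subsection{Two test functions}

We treat two settings in parallel. Each comes with a function $F:\R^d\times\R\to[0,1]$ and a list of parameters.

\paragraph{Setting I (for Theorem~\ref{thm:coupling}).}
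Rescale so that $A=1$, and put $R=1$, $D_N=N^\theta$, $L_N=N$, $\kappa=0$ and $s=\infty$. Fix $\beta\in(0,1)$. For a function $f$ that is $1$-Lipschitz in the maximum norm, let
\[
F(x,t)=\Phi\big(n\{t-f(x)\}\big).
\]

\paragraph{Setting II (for Proposition~\ref{prop:std}).}
Unit variances force $R\ge1$. We may assume $R^2D\le n$, since otherwise the proposition is trivial. Put $\theta=0$, $D_N=D$, $L_N=L$ and $\beta=1$. For $s\in[R^2D/n,2]$, let
\[
F(x,t)=\Pp\Big\{\max_j(x_j+\sqrt sZ_j)+\frac\xi n\le t\Big\},\qquad
\kappa=\frac{\sqrt s}{4\Lambda},\qquad\Lambda=C_1\sqrt{D\log(en)},
\]
where $C_1$ is a large universal constant. Note that $\kappa\le\min\{1,1/g\}$.

\medskip
In both settings $\X\subset[-R,R]^d$ and
\begin{equation}\label{eq:bal}
\bal_m(\X)\le RD_N\max\{1,\sqrt{m/L_N}\}\qquad\text{for all }m,N.
\end{equation}
Put $\ell_N=C_0\log(eNn/\beta)$ with $C_0$ a large universal constant. Thus $e^{-\ell_N}$ is at most any fixed power of $\beta/(eNn)$ that we need.

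For a random vector $U$, write $F_U(x,t)=\E F(x+U,t)$. Define
\[
\cP F=\partial_tF+\kappa\,\partial_t^2F+\beta,\qquad
P_rF(x,t)=\E F(x,t+r+\sqrt{2\kappa r}\,\xi)+\beta r .
\]
In both settings $0\le\partial_tF\le Cn$, so $F$ is $Cn$-Lipschitz in $x$ for the maximum norm. Moreover,
\begin{equation}\label{eq:onesided}
\kappa\,\partial_t^2F_U\ge-\tfrac14(\partial_tF_U+\beta),\qquad\text{and hence}\qquad\cP F_U\ge\beta/2 .
\end{equation}
These facts are clear in Setting~I and follow from Lemma~\ref{lem:gauss} in Setting~II. We compare laws by
\[
\dd(U,V)=\inf\{r\ge0:\ F_U\le P_rF_V\text{ and }F_V\le P_rF_U\text{ everywhere}\}.
\]

\begin{lemma}\label{lem:metric}
The function $\dd$ satisfies the triangle inequality and has the following properties.
\begin{enumerate}[label=(\roman*)]
\item $\dd(U,V)\le Cn\beta^{-1}\E\|U-V\|_\infty$.
\item Suppose that, outside an event of probability $p$, the conditional laws of $U$ and $V$ given a $\sigma$-field $\mathcal G$ are within distance $r$. Then $\dd(Y+U,Y+V)\le r+2p/\beta$ for every $\mathcal G$-measurable $Y$.
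\item If a continuous path of laws satisfies $|\partial_\vartheta F_{U_\vartheta}|\le r(\vartheta)\cP F_{U_\vartheta}$ on $(0,1)$, then $\dd(U_0,U_1)\le\int_0^1r(\vartheta)\,d\vartheta$.
\end{enumerate}
\end{lemma}

The proof is in Appendix~\ref{app:smooth}.

\subsection{Randomly signed traces}

For $0<\delta\le R/\sqrt n$, call a vector \emph{$\delta$-admissible} if it equals $\lambda\delta(x-x')/R$ with $x,x'\in\X$ and $|\lambda|\le1$. Given $\delta$-admissible vectors $v_1,\ldots,v_N$ and a point $x\in\R^d$, define
\begin{equation}\label{eq:u}
u(y,t)=\E F\Big(x+\sum_{i=1}^N(y_i+G_i)v_i,\ t\Big),\qquad
\mathfrak r=\ell_N^7\,\delta D_N\Big\{1+\frac{\varrho(\sum_iv_iv_i^\top)}{\sqrt s}\Big\}.
\end{equation}
We write $\partial_i$ for $\partial/\partial y_i$ and evaluate at $y=0$. One Gaussian integration by parts gives the crude bound $|\partial_i^2u|\le Cn\delta$.

\begin{proposition}\label{prop:hess}
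There is a set $\Omega\subset\R^N$, which depends on the vectors only through $(v_i/\delta)_i$, such that $\Pp(\omega\notin\Omega)\le e^{-4\ell_N}$ for every subgaussian $\omega$, and
\begin{equation}\label{eq:hess}
\Big|\sum_{i=1}^N\omega_i\,\partial_i^2u\Big|\le C\mathfrak r\,\cP u\qquad\text{for all }\omega\in\Omega,\ x\in\R^d,\ t\in\R .
\end{equation}
In Setting~II, every $\omega\in\Omega$ also satisfies
\begin{equation}\label{eq:diag}
\Big|\sum_i\omega_iv_{ij}^2\Big|\le C\ell_N^2\,\delta\sqrt D\,\Big(\sum_iv_{ij}^2\Big)^{1/2},\qquad j\le d.
\end{equation}
\end{proposition}

The uniformity in $x$ matters, because $x$ will depend on $\omega$.

\section{Comparison via path interpolation}\label{sec:path}

\subsection{From signs to Gaussian coefficients}

\begin{proposition}\label{prop:signs}
For $\delta$-admissible $v_1,\ldots,v_N$, we have $\dd(\sum_i\varepsilon_iv_i,\sum_iG_iv_i)\le C\ell_N\mathfrak r$.
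\end{proposition}

\begin{proof}
We first treat coefficients with a Stein kernel. Let $(Y_i,\tau_i)$ be independent pairs with $\E Y_i^2=1$ and $\E[Y_i\phi(Y_i)]=\E[\tau_i\phi'(Y_i)]$ for all smooth $\phi$ with bounded derivative. Suppose that $|\tau_i|\le5+|\xi_i|$ for standard normal variables $\xi_i$. Then $\E\tau_i=1$, and $\omega=(\tau_i-1)_i$ is subgaussian.

Put $U_\vartheta=\sum_i(\sqrt\vartheta Y_i+\sqrt{1-\vartheta}G_i)v_i$. Let $u$ be the function in \eqref{eq:u} formed with the vectors $\sqrt{1-\vartheta}\,v_i$ and the base point $x+\sqrt\vartheta\sum_iY_iv_i$. The heat equation and the Stein identity give
\[
\partial_\vartheta F_{U_\vartheta}=\frac1{2(1-\vartheta)}\,\E\sum_i\omega_i\,\partial_i^2u .
\]
On $\{\omega\in\Omega\}$ the sum is at most $C\sqrt{1-\vartheta}\,\mathfrak r\,\cP u$ in absolute value. By the crude bound, the complementary event contributes at most $CNn\delta\sqrt{1-\vartheta}\,e^{-2\ell_N}\le\sqrt{1-\vartheta}\,\mathfrak r\beta$ to its expectation. Since $\cP u\ge\beta/2$ and $\E\cP u=\cP F_{U_\vartheta}$, Lemma~\ref{lem:metric}(iii) with $r(\vartheta)=C\mathfrak r/\sqrt{1-\vartheta}$ yields
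\begin{equation}\label{eq:stein}
\dd\Big(\sum_iY_iv_i,\sum_iG_iv_i\Big)\le C\mathfrak r .
\end{equation}

We now reach a sign in $O(\ell_N)$ steps of this kind. Let $M_0=0$ and $M_{k+1}=M_k+a_k\upsilon_k$, where $a_k=1-|M_k|$ and the $\upsilon_k$ are independent and uniform on $[-1,1]$. Put $\sigma_k^2=1-M_k^2$. Given $M_k$, the variable
\[
Y=(a_k\upsilon_k+\sigma_{k+1}\xi)/\sigma_k
\]
is centered with variance one. Integration by parts in $\xi$ and in $\upsilon_k$ shows that it has the Stein kernel
\[
\tau=\frac1{\sigma_k^2}\Big\{\sigma_{k+1}^2+\frac{1-\upsilon_k^2}2\,a_k^2\Big(1-\frac{M_{k+1}\xi}{\sigma_{k+1}}\Big)\Big\}.
\]
We have $\sigma_k^2\ge a_k$ and $a_k(1-|\upsilon_k|)\le\sigma_{k+1}^2\le4a_k$. Hence $|\tau|\le5+|\xi|$.

Run an independent copy of this martingale for each $i$, and put $S_k=\sum_i(M_{k,i}+\sigma_{k,i}G_i)v_i$. Apply \eqref{eq:stein} conditionally on $(M_{k,i})_i$, with the vectors $\sigma_{k,i}v_i$. Lemma~\ref{lem:metric}(ii) gives $\dd(S_k,S_{k+1})\le C\mathfrak r$.

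Finally, $a_{k+1}\le a_k(1\pm\upsilon_k)$ with the sign determined by $M_k$, and $\E\sqrt{1+\upsilon_k}<0.95$. So $\E\sigma_k\le\sqrt2(0.95)^k$, and $M_k$ converges to a uniform sign $M_\infty$ with $\E|M_\infty-M_k|\le\E\sigma_k$. For $k=\lceil C\ell_N\rceil$, Lemma~\ref{lem:metric}(i) gives $\dd(S_k,\sum_i\varepsilon_iv_i)\le\delta\le\mathfrak r$.
\end{proof}

\subsection{From empirical to population covariance}

\begin{proposition}\label{prop:cov}
Let $V_1,\ldots,V_N$ be independent $\delta$-admissible random vectors. Put $\widehat S=\sum_iV_iV_i^\top$ and $S=\E\widehat S$. With probability at least $1-e^{-\ell_N}$,
\[
\dd\{N(0,\widehat S),N(0,S)\}\le C_\theta\ell_N^9\,\delta D_N\{1+\varrho(S)/\sqrt s\},
\]
and in Setting~II also $|\varrho(\widehat S)-\varrho(S)|\le C\ell_N^2\sqrt s$.
\end{proposition}

\begin{proof}
Let $V_{i,1}=V_i,V_{i,2},\ldots$ be independent copies, and put $S_k=2^{-k}\sum_i\sum_{l\le2^k}V_{i,l}V_{i,l}^\top$. Then $S_0=\widehat S$ and $S_k\to S$ almost surely.

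Fix $k$ and condition on the unordered pairs $\{V_{i,l},V_{i,l+2^k}\}$, $l\le2^k$. List their $N_k=2^{k+1}N$ members, multiplied by $2^{-(k+1)/2}$, as $v_1,\ldots,v_{N_k}$. These vectors are $\delta_k$-admissible with $\delta_k=2^{-(k+1)/2}\delta$, and
\[
S_{k+1}=\sum_lv_lv_l^\top,\qquad S_k=\sum_l(1+\omega_l)v_lv_l^\top .
\]
Here $\omega$ takes opposite values $\pm1$ on each pair, independently across pairs, so it is subgaussian. With probability at least $1-e^{-\ell_N}$, it lies in the corresponding set $\Omega$ for every $k$. We work on this event.

In Setting~II, \eqref{eq:diag} and $|\sqrt p-\sqrt q|\le|p-q|/\sqrt q$ give $|\varrho(S_k)-\varrho(S_{k+1})|\le C\ell_{N_k}^2\delta_k\sqrt D$. Since $\delta\sqrt D\le\sqrt s$, summation gives $|\varrho(S_k)-\varrho(S)|\le C\ell_N^2\sqrt s$ for every $k$.

In either setting, let $U_\vartheta$ be centered Gaussian with covariance $\sum_l(1+\vartheta\omega_l)v_lv_l^\top$. It is the sum of $\sqrt{1-\vartheta}\sum_lG_lv_l$ and an independent vector. Hence \eqref{eq:hess} gives
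\[
|\partial_\vartheta F_{U_\vartheta}|\le C\mathfrak r_k(1-\vartheta)^{-1/2}\,\cP F_{U_\vartheta},\qquad
\mathfrak r_k=\ell_{N_k}^7\delta_kD_{N_k}\{1+\varrho(S_{k+1})/\sqrt s\}.
\]
So $\dd\{N(0,S_k),N(0,S_{k+1})\}\le C\mathfrak r_k$. These bounds are summable because $\delta_kD_{N_k}=2^{-(k+1)(1/2-\theta)}\delta D_N$. Lemma~\ref{lem:metric}(i) permits the passage to the limit.
\end{proof}

\subsection{General summands}

\begin{proposition}\label{prop:sum}
Let $X_1',\ldots,X_n'$ be independent with values in $\X$. Let $W'$ be their centered normalized sum and $S$ its covariance. Then
\[
\dd\{W',N(0,S)\}\le C_\theta\,\ell_n^{10}\,\frac{RD_n}{\sqrt n}\,\{1+\varrho(S)/\sqrt s\}.
\]
\end{proposition}

\begin{proof}
Take independent copies $X_{i,l}$ of $X_i'$ and put $\overline W_k=2^{-k}n^{-1/2}\sum_i\sum_{l\le2^k}(X_{i,l}-\E X_i')$. Then $\overline W_0$ has the law of $W'$, and
\[
\overline W_k-\overline W_{k+1}=\sum_i\sum_{l\le2^k}V_{i,l},\qquad V_{i,l}=\frac{X_{i,l}-X_{i,l+2^k}}{2^{k+1}\sqrt n}.
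\]
The $N=2^kn$ vectors $V_{i,l}$ are independent and $\delta$-admissible with $\delta=2^{-k-1}R/\sqrt n$. Their covariances add up to $2^{-k-1}S$.

Given the unordered pairs $\{X_{i,l},X_{i,l+2^k}\}$, both $\overline W_{k+1}$ and $\sum V_{i,l}V_{i,l}^\top$ are fixed, and the signs of the $V_{i,l}$ are independent and uniform. Propositions~\ref{prop:signs} and~\ref{prop:cov} and Lemma~\ref{lem:metric}(ii) give
\[
\dd\big\{\overline W_k,\ \overline W_{k+1}+N(0,2^{-k-1}S)\big\}\le C_\theta\ell_N^{10}\delta D_N\{1+\varrho(S)/\sqrt s\},
\]
where the Gaussian vector is independent of $\overline W_{k+1}$. The bound persists if we add an independent $N(0,(1-2^{-k})S)$ vector to both arguments. Sum over $k$, and use $\E\|\overline W_k\|_\infty\to0$ and Lemma~\ref{lem:metric}(i).
\end{proof}

\section{Final assembly}\label{sec:final}

\begin{proof}[Proof of Theorem~\ref{thm:coupling}]
Work in Setting~I, with $f$ the maximum-norm distance to a nonempty closed set $E$. Proposition~\ref{prop:sum} gives $F_W(0,t)\le F_Z(0,t+r)+\beta r$ with $r=C_\theta\ell_n^{10}n^{\theta-1/2}$. Choosing $t=n^{-1}\sqrt{2\log(1/\beta)}$, we obtain
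\[
\Pp(W\in E)\le\Pp\{f(Z)\le2t+r\}+\beta(2+r).
\]
For $\beta=c_\theta(\epsilon/n)^2$ with $c_\theta$ small, the last term is at most $\epsilon$. The resulting inequality for all closed $E$ is equivalent to the existence of a coupling with $\Pp(\|W-Z\|_\infty>2t+r)\le\epsilon$ \citep{Strassen}. This proves \eqref{eq:coupling}. For the last assertion, take $\epsilon=1/n$, note that $A\ge b$, and apply the density bound to the standardized coordinates.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:std}]
Write $\ell=\ell_n$.

\emph{Step 1: blocks.} Put $s_0=R^2D/n$ and $s_k=\min\{2^ks_0,1+s_0\}$. Let $k^*\le\ell$ be the first index with $s_{k^*}=1+s_0$. Let $\dd_k$, $\kappa_k$ and $P_r^{(k)}$ be the objects of Setting~II for $s=s_k$.

Assign each $i$ independently to a block $I_k$, $0\le k<k^*$, with probability $s_{k+1}-s_k\le s_k$. For a given partition, let $W^{(k)}=n^{-1/2}\sum_{i\in I_k}(X_i-\E X_i)$, with covariance $\Sigma^{(k)}$. Let $X_i'$ be independent copies of the $X_i$. Apply Proposition~\ref{prop:cov} to $V_i=\mathbf 1\{i\in I_k\}(X_i-X_i')/\sqrt{2n}$, once unconditionally and once given the partition. The two population matrices are $(s_{k+1}-s_k)\Sigma$ and $\Sigma^{(k)}$. As $2k^*e^{-\ell}<1$, there is a partition such that, for all $k$,
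\[
\varrho(\Sigma^{(k)})\le C\ell^2\sqrt{s_k},\qquad
\dd_k\big\{N(0,\Sigma^{(k)}),\sqrt{s_{k+1}-s_k}\,Z\big\}\le C\ell^{11}RD/\sqrt n .
\]
Fix this partition. Proposition~\ref{prop:sum} then gives
\[
\dd_k\big(W^{(k)},\sqrt{s_{k+1}-s_k}\,Z\big)\le r:=C\ell^{12}RD/\sqrt n .
\]
With $Z$ independent of the data, define
\[
\Theta_k(t)=\Pp\Big\{\max_j\Big(a_j+\sum_{l\ge k}W_j^{(l)}+\sqrt{s_k}Z_j\Big)+\frac\xi n\le t\Big\},\qquad\Theta^*=\Theta_{k^*}.
\]
Averaging the inequalities that define $\dd_k$ over the later blocks, and using \eqref{eq:onesided}, we get
\begin{equation}\label{eq:chain}
\Theta_k\le P_r^{(k)}\Theta_{k+1},\qquad\Theta_{k+1}\le P_r^{(k)}\Theta_k,\qquad\kappa_k\Theta_k''\ge-\tfrac14(\Theta_k'+1).
\end{equation}

\emph{Step 2: removing the smoothing in $t$.} We may assume $\ell^6gr\le cp_0^2$, since otherwise the proposition is trivial. Put $\bar g=g/p_0$, and define $t^*$ by $\Theta^*(t^*)=p_0/2$. We have $(\Theta^*)'\le1+g$, and $\Theta^*$ is log-concave by Pr\'ekopa's theorem. Hence, for every $k$,
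\[
(\Theta^*)''\le Cg^2/p_0\le C\bar g/\kappa_k\qquad\text{on }[t^*,\infty).
\]
Let $\rho=C_2\ell^4\bar gr$ with $C_2$ large. Put $\rho_k=(k^*-k)\rho/\ell$ and $t_k=t^*+12(k^*-k)\ell^2\sqrt{r/g}$. We prove by downward induction that
\begin{equation}\label{eq:induct}
|\Theta_k-\Theta^*|\le\rho_k\qquad\text{on }[t_k,\infty).
\end{equation}
This is trivial for $k=k^*$. Assume it for $k+1$, and write
\[
f=\Theta_k-\Theta^*,\qquad\kappa=\kappa_k,\qquad\eta=\sqrt{2\kappa r},\qquad w=\ell\eta,\qquad h=\ell^2\eta .
\]
Then $t_k\ge t_{k+1}+r+7h$ and $\Pp(|\eta\xi|>w)\le r$. For $t\ge t_{k+1}+r+w$, Taylor's formula gives $\E\Theta^*(t+\eta\xi)\le\Theta^*(t)+C\bar gr$. For such $t$, the first two inequalities in \eqref{eq:chain} yield
\begin{equation}\label{eq:two}
f(t)\le\rho_{k+1}+C\bar gr,\qquad\E f(t+\eta\xi)\ge-\rho_{k+1}-C\bar gr .
\end{equation}
It remains to bound $f(t)$ from below.

Suppose first that $h>\kappa$. Then $\eta=2\kappa r/\eta<2\ell^2r$. Monotonicity and \eqref{eq:chain} give $\Theta_k(t)\ge\Theta_{k+1}(t-w-r)-2r$. So $f(t)\ge-\rho_{k+1}-C\ell^3gr$ for $t\ge t_k$.

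Suppose now that $h\le\kappa$. By \eqref{eq:chain}, $\kappa f''\ge-f'/4-C\bar g$ on $[t^*,\infty)$. So $e^{t/(4\kappa)}\{f'(t)+4C\bar g\}$ is nondecreasing there. Let $t\ge t_{k+1}+r+6h$. By \eqref{eq:two}, $f\le2\rho$ on $[t-3h,\infty)$, and there are points $t_-\in[t-2w,t]$ and $t_+\in[t,t+2w]$ with $f(t_\pm)\ge-2\rho$. The mean value theorem gives a point of $[t_--h,t_-]$ where $f'\ge-4\rho/h$, and a point of $[t_+,t_++h]$ where $f'\le4\rho/h$. Both lie within $3h\le3\kappa$ of $t$, so the monotonicity implies
\[
|f'(t)|\le C(\rho/h+\bar gh/\kappa).
\]
Consequently, for $t\ge t_k$,
\[
f(t)\ge\E f(t+\eta\xi)-C\eta(\rho/h+\bar gh/\kappa)-2r\ge-\rho_{k+1}-C\rho/\ell^2-C\ell^2\bar gr .
\]
In both cases the loss is at most $\rho/\ell$, because $C_0$ and $C_2$ are large. This proves \eqref{eq:induct}.

\emph{Step 3: conclusion.} By Gaussian concentration and $g\le\sqrt D$, we have $\sqrt{s_0}\|Z\|_\infty+|\xi|/n\le r$ with probability at least $1-r$. So $\Pp\{T_n(a)\le t\}$ lies between the two numbers $\Theta_0(t\pm r)\pm r$. Likewise, $\Pp\{T_n^G(a)\le t\}$ is within $Cgr$ of $\Theta^*(t\pm r)$. If the latter probability is at least $p_0$, then $\Theta^*(t-r)\ge3p_0/4$, and therefore $t-r\ge t^*+p_0/(12g)\ge t_0$. By \eqref{eq:induct}, the two probabilities differ by at most $\rho+Cgr$.
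\end{proof}

\section{Discussion}\label{sec:discussion}

Our results fall short of a complete answer in two ways. First, we have not optimized the powers of $\log n$, and the factor $(1-\alpha)^{-2}$ in Theorem~\ref{thm:level} is presumably unnecessary. Removing both would give a bound that contains the one of \citet{HC} up to a constant.

Second, the balancing numbers depend on the symmetric convex hull of the coordinate functionals. This is unavoidable for the coupling, by Example~\ref{ex:lowcoupling}. For a single maximum, it is natural to ask whether $\Gamma$ can be replaced by Talagrand's $\gamma_1$ functional of the coordinates themselves, in the supremum metric on $\X$. We have not proved this.

\appendix

\section{Literature}\label{app:lit}

Gaussian approximation with logarithmic dependence on $d$ began with \citet{CCK13}. Under unrestricted covariance, the exponent of $n$ was improved to $1/4$ by \citet{CCKK22}, to $1/3$ by \citet{GZ}, and to $1/2$ by \citet{LM} and \citet{CCKK26}. The last logarithm for bounded data was removed by \citet{AL} for nondegenerate covariance and by \citet{HC} in general. The bounds of \citet{CCKK26} and \citet{HC} adapt to the Gaussian width but keep a factor $\log d$.

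Theorem~\ref{thm:coupling} belongs to the theory of strong approximation. For empirical distribution functions on $\R^k$, the rate $n^{-1/2}$ up to logarithms is due to \citet{KMT} for $k=1$ and to \citet{Tus} for the uniform law with $k=2$. For $k\ge3$, the bounds known to us lose a power of $n$. \citet{Kolt} and \citet{Rio} treat function classes with good Haar expansions, and for some classes their results already give the rates of Example~\ref{ex:entropy}. \citet{Zhai} and \citet{EMZ} obtain near-optimal couplings in Euclidean norm. \citet{Beck} used discrepancy to prove lower bounds for strong approximation, and Theorem~\ref{thm:coupling} is an upper bound of the same kind.

Several tools are borrowed. Stein kernels were used for strong approximation by \citet{Chatterjee}, and martingale embeddings by \citet{EMZ}. \citet{DNTT} brought $K$-convexity into vector balancing. Lemma~\ref{lem:chain} is a variant of the chaining arguments for restricted isometries \citep{RV}. Smoothing by the resolvent of a reversible chain appears in the Markov cotype of \citet{Ball}. The Gaussian barycenters of facets, and integration by parts on them, are central in \citet{GZ}, \citet{LM} and \citet{HC}. The monotonicity in Lemma~\ref{lem:gauss} is as in \citet{CCK15}.

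\section{Examples}\label{app:examples}

\begin{example}[Convex function classes]\label{ex:entropy}
Let $\mathcal F$ be a uniformly bounded convex symmetric class whose covering numbers in the supremum norm satisfy $\log N(\eta)\le A'\eta^{-p}$, with $p<2$. Let $X_{ij}=f_j(Y_i)-\E f_j(Y_i)$, where $f_j\in\mathcal F$ and the $Y_i$ are independent. Let $\X$ be the set of possible values of the $X_i$.

Suppose that $x_1,\ldots,x_m\in\X$ satisfy $\|\sum_k\lambda_kx_k\|_\infty\ge\eta\|\lambda\|_1$ for all $\lambda$. By duality, each point of $\{-\eta,\eta\}^m$ equals $(\langle w,x_k\rangle)_k$ for some $w$ with $\|w\|_1\le1$. The corresponding $2^m$ functions $\sum_jw_jf_j\in\mathcal F$ are $\eta$-separated. Hence $2^m\le N(\eta/3)$, and so $\bal_m(\X)=O(m^{1-1/p})$.

Under Assumption~\ref{as:var}, Dudley's entropy bound gives $g=O(1)$. Theorems~\ref{thm:level} and~\ref{thm:coupling} now yield the rates in Section~\ref{sec:intro}. For comparison, discretizing at scale $\eta$ and applying \citet{HC} costs about $\eta^{1-p/2}+\eta^{-p}/\sqrt n$, whose minimum has order $n^{-(2-p)/(4+2p)}$.
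\end{example}

\begin{example}[Empirical distribution functions]
Let $Y_1,\ldots,Y_n$ be independent in $\R^k$ with arbitrary laws. For any $y_1,\ldots,y_d\in\R^k$, put $X_{ij}=\mathbf 1\{Y_i\le y_j\}$, with the order taken coordinatewise. Any $m$ points have discrepancy at most $C_k\{\log(em)\}^k$ with respect to axis-parallel boxes \citep{Nikolov}. So Theorem~\ref{thm:coupling} applies with $\theta=1/\{4\log(en)\}$ and $A=C_k'\{\log(en)\}^k$. With probability at least $1-1/n$, the empirical process on the grid is within $C_k''n^{-1/2}\{\log(en)\}^{k+C}$ of its Gaussian counterpart. The constants do not depend on the grid.
\end{example}

\begin{example}[Sharpness of Theorem~\ref{thm:level}]
Let $m\le n$ and $0<\eta\le1$. Index $d=2^m$ coordinates by $j\in\{-1,1\}^m$. With independent signs $\varepsilon_i,\varepsilon_i'$, put $X_{ij}=\varepsilon_i+\eta\,j_i\varepsilon_i'$ for $i\le m$ and $X_{ij}=\varepsilon_i$ for $i>m$. Suppose that $\Delta=\eta m/\sqrt n$ lies in $[C/\sqrt n,c]$, with $C$ large and $c$ small.

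Then $b=1$, and $R$, $B_n$ and $g$ are bounded. The set $\X$ of possible observations spans a space of dimension $m+1$, so $\bal_k(\X)=0$ for $k>m+1$. For $k\le m+1$, signs that cancel the common parts give $\bal_k(\X)\le1+\eta k$. So $\Gamma(\X)\le C\eta m$. On the other hand,
\[
T_n(0)=n^{-1/2}\sum_i\varepsilon_i+\Delta,\qquad T_n^G(0)\overset{d}{=}\xi+\frac\Delta m\sum_{i\le m}|G_i| .
\]
By the Berry--Esseen theorem, their distribution functions at $t$ differ by $(1-\sqrt{2/\pi})\varphi(t)\Delta+O(\Delta^2+n^{-1/2})$. The Gaussian median is $O(\Delta)$, so the error at $\alpha=1/2$ is at least $c\Gamma(\X)/\sqrt n$. As $\eta$ varies, $\eta m$ covers the whole range from a constant to a multiple of $\min\{L,\sqrt n\}$.
\end{example}

\begin{example}[Sharpness of Theorem~\ref{thm:coupling}]\label{ex:lowcoupling}
Let $\X$ be any symmetric set, and let $m\le n$ with $\bal_m(\X)>0$. Choose $x_1,\ldots,x_m\in\X$ that attain at least half of $\bal_m(\X)$. Put $X_i=\varepsilon_ix_i$ for $i\le m$ and $X_i=0$ otherwise. Then $Z=n^{-1/2}\sum_iG_ix_i$, and under every coupling
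\[
\|W-Z\|_\infty\ge\frac{\bal_m(\X)}{2m\sqrt n}\sum_{i\le m}\big||G_i|-1\big| .
\]
The right side is at least $c\bal_m(\X)/\sqrt n$ with probability at least $1/2$.
\end{example}

\section{Supporting results for Section~\ref{sec:smooth}}\label{app:smooth}

\begin{lemma}\label{lem:gauss}
Let $Z$ be a nonsingular centered Gaussian vector with unit variances and $g=\E\|Z\|_\infty$. Put $F_0(x,t)=\Pp\{\max_j(x_j+\sqrt sZ_j)\le t\}$ and $q_j=-\partial F_0/\partial x_j$. Then
\[
\partial_tF_0=\sum_jq_j\le(1+g)/\sqrt s .
\]
If also $D\ge1$, $g\le2\sqrt D$ and $D/n\le s\le2$, then, with $\kappa$ as in Setting~II,
\[
\kappa\sum_j(\partial_tq_j)_-\le\tfrac14(\partial_tF_0+1).
\]
\end{lemma}

The density bound and \eqref{eq:onesided} extend to singular $\Sigma$ by approximation.

\begin{proof}
Put $a_j=(t-x_j)/\sqrt s$. Then $q_j=s^{-1/2}\varphi(a_j)\pi_j(t)$, where $\pi_j(t)$ is the conditional probability that the maximizer is $j$, given $Z_j=a_j$. Regress the other coordinates on $Z_j$. Since the correlations are at most one, $\pi_j$ is nondecreasing.

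Hence $\pi_j(t)\{1-\Phi(a_j)\}$ is at most the probability that $j$ is the maximizer and $Z_j>a_j$. These events are disjoint, and $\varphi(a)\le(1+a_+)\{1-\Phi(a)\}$. With $Y=\|Z\|_\infty$, every nonnegative nondecreasing function $h$ therefore satisfies
\[
\sqrt s\sum_jq_jh(a_j)\le\E[(1+Y)h(Y)].
\]
The choice $h=1$ gives the first claim. Monotonicity of $\pi_j$ also gives $\partial_tq_j\ge-a_jq_j/\sqrt s$. So
\[
\sum_j(\partial_tq_j)_-\le\frac\Lambda{\sqrt s}\,\partial_tF_0+\frac1s\,\E[(1+Y)Y\mathbf 1\{Y>\Lambda\}].
\]
By Gaussian concentration, the last term is at most $Cn\,\Pp(Y>\Lambda)^{1/2}\le1/4$ when $C_1$ is large. Multiply by $\kappa=\sqrt s/(4\Lambda)\le1$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:metric}]
The maps $P_r$ preserve order, commute with averaging in $x$, and satisfy $P_rP_{r'}=P_{r+r'}$. This gives the triangle inequality. Let $P_r^0$ be the linear part of $P_r$. Then $\partial_rP_rF_U=P_r^0(\cP F_U)\ge\beta/2$. So increasing $r$ by $2p/\beta$ absorbs an additive error $p$. This proves (i), because $F$ is $Cn$-Lipschitz. It also proves (ii), because $0\le F\le1$.

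For (iii), put $r_\vartheta=\int_0^\vartheta r$. The derivative of $P_{r_\vartheta}F_{U_\vartheta}$ in $\vartheta$ is $P^0_{r_\vartheta}\{\partial_\vartheta F_{U_\vartheta}+r(\vartheta)\cP F_{U_\vartheta}\}\ge0$. Hence $F_{U_0}\le P_{r_1}F_{U_1}$. Reversing the path gives the other inequality.
\end{proof}

\section{The Hessian bound}\label{app:hess}

We prove Proposition~\ref{prop:hess}. In this appendix $\ell$, $D$ and $L$ stand for $\ell_N$, $D_N$ and $L_N$. Define the convex symmetric set
\[
K=\big\{(\langle w,v_i\rangle/\delta)_{i\le N}:\ \|w\|_1\le1\big\}\subset[-2,2]^N .
\]
For $z\in\R^N$, write $\psi_1(z)=(z_i^2)_i$ and $\psi_2(z)=(z_i|z_i|)_i$, and put
\[
\mathcal N(z)=\sqrt D\,\|z\|_3^{3/2}+D'\|z\|_2,\qquad D'=D/\sqrt L+1/\sqrt N .
\]

\subsection{A chaining estimate}

\begin{lemma}\label{lem:chain}
Let $\Omega$ be the set of $\omega\in\R^N$ such that $\|\omega\|_\infty\le\ell$ and
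\begin{equation}\label{eq:RV}
|\langle\omega,\psi(z)\rangle|\le C_3\ell^2\mathcal N(z)\qquad\text{for all }z\in2K\text{ and }\psi\in\{\psi_1,\psi_2\}.
\end{equation}
If $C_3$ is a large universal constant, then $\Pp(\omega\notin\Omega)\le e^{-4\ell}$ for every subgaussian $\omega$.
\end{lemma}

\begin{proof}
A set $K_0\subset[-1,1]^M$ \emph{$\gamma$-shatters} a set $I$ of coordinates if there are levels $h_i$ such that, for each choice of signs $\sigma_i$, some $z\in K_0$ has $\sigma_i(z_i-h_i)\ge\gamma$ for all $i\in I$. We use \citet[Lemma~3.5]{ABCH} in the following form. If $\eta\le1$ and $K_0$ does not $c\eta$-shatter more than $m$ coordinates, then it has an $\eta$-net in the maximum norm of cardinality at most $\exp\{C(1+m)\log^2(eM/\eta)\}$.

Write $v_i=\lambda_i\delta(x_i-x_{N+i})/R$, and let $K_0=\{(\langle w,x_i\rangle/R)_{i\le2N}:\|w\|_1\le1\}$. Then $2K$ is the image of $K_0$ under a $4$-Lipschitz map. If $K_0$ $\gamma$-shatters a set $I$ of $m$ coordinates, comparing two opposite sign patterns gives $\|\sum_{i\in I}\mu_ix_i\|_\infty\ge R\gamma\|\mu\|_1$ for all $\mu$. By \eqref{eq:bal}, $m\gamma\le D\max\{1,\sqrt{m/L}\}$.

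Let $\eta_k=2^{2-k}$ for $0\le k\le k_0$, where $k_0$ is the first index with $\eta_{k_0}\le1/N$. By the above, $2K$ has an $\eta_k$-net whose log-cardinality is at most $h_k^2$, where
\[
h_k=C\ell\Big(\sqrt{D/\eta_k}+\frac D{\eta_k\sqrt L}\Big).
\]
For $k=0$ take the net $\{0\}$.

Given $z\in2K$, take a nearest point of the $k$th net and soft-threshold each of its coordinates at level $2\eta_k$. The resulting vector $z^{(k)}$ satisfies $|z_i^{(k)}|\le(|z_i|-\eta_k)_+$ and $|z_i^{(k)}-z_i|\le3\eta_k$. The link $y^{(k)}=\psi(z^{(k)})-\psi(z^{(k-1)})$ therefore has $|y_i^{(k)}|\le18\eta_k|z_i|\mathbf 1\{|z_i|>\eta_k\}$. Hence
\[
\|y^{(k)}\|_2\le18\min\big\{\sqrt{\eta_k}\,\|z\|_3^{3/2},\ \eta_k\|z\|_2\big\}.
\]
There are at most $2e^{2h_k^2}$ possible links at level $k$. By a union bound, with probability at least $1-e^{-4\ell}$, we have $\|\omega\|_\infty\le\ell$ and all links satisfy
\[
|\langle\omega,y^{(k)}\rangle|\le Ch_k\|y^{(k)}\|_2\le C\ell\,\mathcal N(z).
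\]
Sum over the $k_0\le\ell$ levels. The remainder is $|\langle\omega,\psi(z)-\psi(z^{(k_0)})\rangle|\le6\ell\|z\|_2/\sqrt N\le6\ell\,\mathcal N(z)$.
\end{proof}

Fix $\omega\in\Omega$ for the rest of the appendix.

\subsection{Lipschitz test functions}

Consider Setting~I, where $L=N$ and $D'\le2D/\sqrt N$. Let $\|\cdot\|_K$ be the norm on the span of $K$ with unit ball $K$.

\begin{lemma}\label{lem:linear}
Let $H$ be a symmetric matrix with range in the span of $K$. Then
\[
\Big|\sum_i\omega_iH_{ii}\Big|\le C\ell^5D\,(\E\|HG\|_K^2)^{1/2}.
\]
\end{lemma}

\begin{proof}
Normalize so that $\E\|HG\|_K^2=1$. By Jensen's inequality, $\E\|HBG\|_K^2\le1$ for every matrix $B$ of operator norm at most one. In particular, we may treat the positive and negative parts of $H$ separately, and so assume $H\succeq0$.

For $\tau>0$, put $H_\tau=\tau H(H+\tau I)^{-1}$ and $z=H_\tau G$. Then $\E\|z\|_K^2\le1$ and $\|z\|_2\le\tau\|G\|_2$. Since $\int_0^\infty\lambda^2(\lambda+\tau)^{-2}d\tau=\lambda$,
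\[
H_{ii}=\int_0^\infty\E z_i^2\,\frac{d\tau}{\tau^2}.
\]
Put $S=\E\|z\|_3^3$. Applying \eqref{eq:RV} to $z/\|z\|_K$ gives, for every $\omega'\in\Omega$,
\[
|\langle\omega',\psi(z)\rangle|\le\mathcal M:=C\ell^2\Big\{\sqrt{D\|z\|_K}\,\|z\|_3^{3/2}+\frac{D\|z\|_K\|z\|_2}{\sqrt N}\Big\}.
\]
By Cauchy--Schwarz, $\E\mathcal M\le C\ell^2(\sqrt{DS}+D\tau)$.

To bound $S$, note that $\E z_i^2=(H_\tau^2)_{ii}\le\tau(H_\tau)_{ii}$. Gaussian integration by parts gives
\[
\E[G_iz_i|z_i|]=2(H_\tau)_{ii}\,\E|z_i|\ge\frac2\tau\,\E z_i^2\,\E|z_i|=\frac{\E|z_i|^3}\tau .
\]
So $S/\tau\le\E\langle G,\psi_2(z)\rangle$. On $\{G\in\Omega\}$ the inner product is at most $\mathcal M$. It is always at most $2\tau\sqrt N\|G\|_2^2\|z\|_K$, so the event $\{G\notin\Omega\}$ contributes at most $C\tau N^{3/2}e^{-\ell}\le\tau$. Thus $S/\tau\le C\ell^2(\sqrt{DS}+D\tau)$, which implies $S\le C\ell^4D\tau^2$.

It follows that $|\E\langle\omega,\psi_1(z)\rangle|\le C\ell^4D\tau$. Integration over $1/N\le\tau\le N$ gives $C\ell^5D$. The remaining values of $\tau$ contribute at most $5\ell$, because $\|\omega\|_\infty\le\ell$ and $\E\|z\|_2^2\le N\min\{\tau^2,4\}$.
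\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:hess} in Setting~I]
The gradient of $y\mapsto f(x+\sum_iy_iv_i)$ exists almost everywhere and lies in $\delta K$. Write $\delta\zeta$ for its value at $G$, and put $w=\partial_tF(x+\sum_iG_iv_i,t)\in[0,n]$. Then $\nabla^2u=-\delta H$ with $H=\E[w\zeta G^\top]$. The matrix $H$ is symmetric because it is a multiple of a Hessian. Also, $HG$ is the projection of $w\zeta$ onto the linear functions of $G$.

We use two standard facts about a normed space $E$ of dimension at most $N$. The projection onto linear functions of $G$ has norm at most $C\log(eN)$ on $E$-valued $L^2$ \citep[Theorem~2.5]{Pisier}. For $q\ge2$, an $E$-valued centered Gaussian vector has $L^q$ norm at most $C\sqrt q$ times its $L^2$ norm \citep[Corollary~3.2]{LT}. Apply both to the dual of $\|\cdot\|_K$ with $q=\ell$. By duality,
\[
(\E\|HG\|_K^2)^{1/2}\le C\ell^{3/2}\|w\|_{L^{\ell/(\ell-1)}}\le C\ell^{3/2}(\E w)^{1-1/\ell}n^{1/\ell}\le C\ell^{3/2}(\E w+ne^{-\ell}).
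\]
Since $\E w=\partial_tu$ and $ne^{-\ell}\le\beta$, the right side is at most $C\ell^{3/2}\cP u$. Lemma~\ref{lem:linear} gives \eqref{eq:hess}.
\end{proof}

\subsection{Orthant probabilities}

\begin{proof}[Proof of Proposition~\ref{prop:hess} in Setting~II]
Here $D\le4L$, so $D'\le C\sqrt D$. Also $D'\sqrt{\min\{L,N\}}\le2D$. Put $\zeta_j=(v_{ij}/\delta)_{i\le N}\in K$. Then $\mathcal N(\zeta_j)\le C\sqrt D\|\zeta_j\|_2$, which proves \eqref{eq:diag}.

Both sides of \eqref{eq:hess} depend continuously on $\Sigma$, since all their derivatives fall on Gaussian convolutions. We may therefore assume that $\Sigma$ is nonsingular, with $g\le2\sqrt D$.

\emph{Step 1: a reversible chain.} Let $U(x)=\E F(x+\sum_iG_iv_i,t)$, and put
\[
p_j=-\frac{\partial U}{\partial x_j}>0,\qquad w_{jk}=\frac{\partial^2U}{\partial x_j\partial x_k}\ge0\quad(j\ne k),\qquad S=\sum_jp_j=\partial_tu .
\]
The signs hold because $U$ is a distribution function evaluated at $(t-x_j)_j$. Averaging Lemma~\ref{lem:gauss} gives $\kappa\sum_j(\partial_tp_j)_-\le(S+1)/4$. Hence
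\begin{equation}\label{eq:Plower}
\cP u\ge\frac{S+1}2+\kappa\sum_j|\partial_tp_j| .
\end{equation}
Give $(J,G)$ the law $\mathbb Q$ with density $-S^{-1}(\partial F/\partial x_j)(x+\sum_iG_iv_i,t)$ with respect to the product of counting measure and Gaussian measure. Then $\mathbb Q(J=j)=p_j/S$, and the marginal density of $G$ is at most $Cn/S$.

If $S\le Cne^{-\ell}$, Gaussian integration by parts and Cauchy--Schwarz give $|\partial_i^2u|\le C\delta\sqrt{nS}$, and \eqref{eq:hess} is immediate. So assume that the marginal density of $G$ is at most $e^\ell$. Define
\[
\mu_j=\E_{\mathbb Q}(G\mid J=j),\qquad c_j=\frac{\delta\,\partial_tp_j}{p_j},\qquad
(\cL y)_j=\frac\delta{p_j}\sum_{k\ne j}w_{jk}(y_k-y_j).
\]
The operator $\cL$ generates a Markov chain on $\{1,\ldots,d\}$ that is reversible for the law of $J$. It acts coordinatewise on vector-valued functions of $j$.

Since $\partial_t=-\sum_k\partial/\partial x_k$ on $U$, we have $\delta(\nabla^2U\,y)_j=p_j\{(\cL y)_j+c_jy_j\}$ for all $y\in\R^d$. Gaussian integration by parts gives $(\nabla^2U\,v_i)_j=-p_j\mu_{j,i}$. Combining these identities, and evaluating functions of the state at $J$ under $\E_{\mathbb Q}$, we get
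\begin{equation}\label{eq:force}
-\cL\zeta=\mu+c\zeta,\qquad
\partial_i^2u=\delta S\big\{\E_{\mathbb Q}[c\,\zeta_i^2]-\E_{\mathbb Q}[\zeta_i(-\cL\zeta_i)]\big\}.
\end{equation}
In \eqref{eq:force} and below, $\zeta_i$ means the $i$th coordinate of $\zeta_J$. Put $\Delta=\E_{\mathbb Q}[|c|\,\|\zeta\|_2]$ and $\varrho=\varrho(\sum_iv_iv_i^\top)$, so that $S\Delta\le\varrho\sum_j|\partial_tp_j|$. By \eqref{eq:diag},
\begin{equation}\label{eq:spokes}
\big|\E_{\mathbb Q}[c\,\langle\omega,\psi_1(\zeta)\rangle]\big|\le C\ell^2\sqrt D\,\Delta .
\end{equation}

\emph{Step 2: the resolvent.} For $\tau>0$, the operator $\mathcal R_\tau=(I-\tau\cL)^{-1}$ is a Markov kernel that preserves the law of $J$. Therefore $z=\zeta-\mathcal R_\tau\zeta$ takes values in $2K$. By \eqref{eq:force} and the spectral theorem,
\begin{equation}\label{eq:resolvent}
\frac z\tau-\cL z=\mu+c\zeta,\qquad
\E_{\mathbb Q}[\zeta_i(-\cL\zeta_i)]=\int_0^\infty\E_{\mathbb Q}z_i^2\,\frac{d\tau}{\tau^2}.
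\end{equation}
In particular, $z=\tau\mathcal R_\tau(\mu+c\zeta)$.

Let $e_j$ be a unit vector in the direction of $\mu_j$, and put $Y=\max_j|\langle e_j,G\rangle|$. Under Gaussian measure, $\|Y\|_{L^\ell}\le C\sqrt{\min\{L,N\}+\ell}$. The bound on the density of $G$ gives
\[
\E_{\mathbb Q}\|\mu\|_2\le\E_{\mathbb Q}Y\le e\|Y\|_{L^\ell}.
\]
Hence
\begin{equation}\label{eq:l2}
D'\,\E_{\mathbb Q}\|z\|_2/\tau\le D'(\E_{\mathbb Q}\|\mu\|_2+\Delta)\le C(\sqrt\ell\,D+\sqrt D\,\Delta).
\end{equation}

Next define
\[
\chi(z)=\frac{\psi_2(z)}{\max\{\|z\|_3^{3/2},\,\tau\sqrt D\}} .
\]
This is the gradient of an increasing convex function of $\|z\|_3$, so it is a monotone map. By reversibility, $\E_{\mathbb Q}\langle\chi(z),-\cL z\rangle\ge0$. Moreover, $\|\chi(z)\|_2\le\|z\|_\infty^{1/2}\le2$ and $\langle\chi(z),z\rangle\ge\|z\|_3^{3/2}-\tau\sqrt D$. Pairing the first identity in \eqref{eq:resolvent} with $\chi(z)$ gives
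\[
\E_{\mathbb Q}\|z\|_3^{3/2}/\tau\le\sqrt D+\E_{\mathbb Q}\langle\chi(z),G\rangle+2\Delta .
\]
On $\{G\in\Omega\}$, \eqref{eq:RV} gives $\langle\chi(z),G\rangle\le C\ell^2\{\sqrt D+D'\|z\|_2/(\tau\sqrt D)\}$. The event $\{G\notin\Omega\}$ contributes at most $2e^\ell\sqrt Ne^{-2\ell}\le1$ to the expectation. Together with \eqref{eq:l2}, this proves
\begin{equation}\label{eq:Nbound}
\E_{\mathbb Q}\mathcal N(z)\le C\ell^{5/2}\tau\,(D+\sqrt D\,\Delta).
\end{equation}

\emph{Step 3: integration in $\tau$.} By \eqref{eq:RV} and \eqref{eq:Nbound},
\[
\int_{e^{-\ell}}^{N}\big|\E_{\mathbb Q}\langle\omega,\psi_1(z)\rangle\big|\,\frac{d\tau}{\tau^2}\le C\ell^6(D+\sqrt D\,\Delta).
\]
The range $\tau>N$ contributes at most $16\ell$, because $\|z\|_2^2\le16N$.

For $\tau<e^{-\ell}$, we use $\E_{\mathbb Q}\|z\|_2^2\le\tau^2\,\E_{\mathbb Q}\|\mu+c\zeta\|_2^2$. Jensen's inequality gives $S\,\E_{\mathbb Q}\|\mu\|_2^2\le CnN$. Integration by parts in the variable $\xi$ that defines $F$ gives $\partial_tp_j=-n\E[\xi q_j]$ and $p_j=\E q_j$, where $q_j$ is evaluated at $(x+\sum_iG_iv_i,\,t-\xi/n)$. By Cauchy--Schwarz and Lemma~\ref{lem:gauss}, $S\,\E_{\mathbb Q}c^2\le Cn^3$. So this range contributes at most $C\ell Nn^3e^{-\ell}/S\le1/S$.

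Combining these bounds with \eqref{eq:force} and \eqref{eq:spokes}, we obtain
\[
\Big|\sum_i\omega_i\,\partial_i^2u\Big|\le C\ell^6\delta\Big\{DS+\sqrt D\,\varrho\sum_j|\partial_tp_j|+1\Big\}.
\]
Finally, $\sqrt D\varrho=4\Lambda\sqrt D\,(\varrho/\sqrt s)\,\kappa\le C\sqrt\ell\,D(\varrho/\sqrt s)\,\kappa$. By \eqref{eq:Plower}, the right side is at most $C\mathfrak r\,\cP u$.
\end{proof}

\end{document}
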